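\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\E}{\mathrm E}
\newcommand{\dd}{\mathrm d}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title[Steady states of the 2d KPZ equation]{The steady states of the
two-dimensional KPZ equation below the crossover length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the KPZ equation on the plane, with a noise of strength $\beta$ that is white
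in time and correlated in space on the unit scale. Its steady states are not explicit.
Renormalization group calculations predict that they resemble a Gaussian free field,
with a scale-dependent variance, up to the crossover length $\Lambda=e^{2\pi/\beta^2}$.
We prove this as $\beta\downarrow0$, on all scales $1\ll L\ll\Lambda$. Modulo affine
functions, the convergence is uniform over all sufficiently late times and over all
initial conditions with stationary increments. In particular it holds for every
translation invariant steady state. For interfaces without tilt we also obtain the
stationary Edwards--Wilkinson dynamics and the convergence of covariances.
\end{abstract}

\maketitle

\section{Introduction and main results}

We begin with a theorem for general initial conditions. A sharper one follows for
interfaces without tilt, and a plan of the paper ends the section.

\subsection{Steady states in two dimensions}

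The Kardar--Parisi--Zhang equation \cite{KPZ86} describes a randomly growing interface.
On the plane, with a noise that has been smoothed in space, it reads
\begin{equation}\label{eq:KPZ}
 \partial_t h=\tfrac12\Delta h+\tfrac12|\nabla h|^2+\beta\,j*\xi-\tfrac12\beta^2R(0),
 \qquad h(0,\cdot)=h_0 .
\end{equation}
Here $\xi$ is space-time white noise, $j$ is a fixed smooth symmetric probability
density supported in $\{|x|\le\frac12\}\subset\R^2$, and $R:=j*j$. The solution is
$h=\log u$, where $u$ is the Feynman--Kac solution of the It\^o equation
$\partial_tu=\frac12\Delta u+\beta u\,(j*\xi)$.

Let $g_t(x)=(2\pi t)^{-1}e^{-|x|^2/2t}$ and $P_tf=g_t*f$. A random continuous function
$h_0$, independent of $\xi$, is called \emph{admissible} if
\begin{itemize}
\item the law of $h_0(x+\cdot)-h_0(x)$ does not depend on $x$;
\item almost surely $P_te^{h_0}(0)<\infty$ for all $t>0$, so that the solution exists
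for all times.
\end{itemize}
No moment or mixing condition is imposed. An admissible $h_0$ is a \emph{steady state}
if the law of $h(t,\cdot)-h(t,0)$ does not depend on $t$.

In dimension one, with white noise, Brownian motion is a steady state \cite{BG97}. In
dimension three and higher, for small $\beta$, the field $u$ stays bounded in $L^2$ as
$t\to\infty$, and the stationary solution has Gaussian free field fluctuations, see
\cite{CNN22}. In dimension two, Dunlap \cite{D20} proved that there are solutions whose
gradient is stationary in space and time, but there is no formula for their law. Nor
can they be reached by estimating moments of $u$: for every $\beta>0$ the second moment
of $u(t,x)$ grows exponentially in $t$.

There is nevertheless a precise prediction, which comes from the renormalization group
analysis of Tang, Nattermann and Forrest \cite{TNF90,NT92}. Define the \emph{crossover
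length} and the \emph{running coupling} at scale $L\in[1,\Lambda)$ by
\begin{equation}\label{eq:kappaL}
 \Lambda:=e^{2\pi/\beta^2},\qquad
 \kappa_L:=\frac{2\pi}{\log(\Lambda/L)}=\frac{\beta^2}{1-\frac{\beta^2}{2\pi}\log L}.
\end{equation}
On scales $L\ll\Lambda$, the saturated interface should behave like the equilibrium of
the linear Edwards--Wilkinson equation with noise variance $\kappa_L$. Power-law
roughness should set in only beyond $\Lambda$.

We prove the first part of this prediction in its whole range. All limits below are
taken along an arbitrary sequence of pairs $(\beta,L)$ such that
\begin{equation}\label{eq:regime}
 \beta\to0,\qquad L\to\infty,\qquad L/\Lambda\to0 .
\end{equation}
Note that $\kappa_L\to0$. Let $\cD_0$ be the set of $\phi\in C_c^\infty(\R^2)$ with
$\int\phi=0$, and let $\cD_1$ be the set of $\phi\in\cD_0$ with
$\int x\,\phi(x)\,\dd x=0$. We set
\[
 \langle f,\phi\rangle_L:=\int_{\R^2}f(Lx)\,\phi(x)\,\dd x,\qquad
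 \mathfrak h(t,\phi):=\frac{\langle h(t,\cdot),\phi\rangle_L}{\sqrt{\kappa_L}} .
\]
The limit will be the stationary solution of $\partial_\tau v=\frac12\Delta v+\xi$,
namely
\begin{equation}\label{eq:v}
 v(\tau,\phi):=\int_{-\infty}^\tau\int_{\R^2}P_{\tau-s}\phi(x)\,\xi(s,x)\,\dd x\,\dd s,
 \qquad \phi\in\cD_0 .
\end{equation}
For fixed $\tau$ this is the Gaussian free field on the plane, with covariance kernel
$-\frac1{2\pi}\log|x-y|$.

\begin{theorem}[Gaussian free field from any initial condition]\label{th:general}
Assume \eqref{eq:regime}. Let $h_0$ be admissible and let $t_0\ge L^2\kappa_L^{-7}$,
both depending on $(\beta,L)$ in an arbitrary way. Then, for every $\phi\in\cD_1$,
\[
 \mathfrak h(t_0,\phi)\ \xrightarrow{\ d\ }\ v(0,\phi).
\]
In particular, $\kappa_L^{-1/2}\langle h_0,\phi\rangle_L\to v(0,\phi)$ in law for every
sequence of steady states $h_0$.
\end{theorem}

\begin{remark}
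Affine functions have to be factored out in this generality, because adding
$\theta\cdot x$ to a steady state gives another steady state. We do not need to know
whether the steady state with a given tilt is unique. The exponent $7$ has not been
optimized. What matters is that $t_0$ has no upper bound.
\end{remark}

Let us compare with earlier results. These are usually stated with $L=1/\varepsilon$ and
$\beta^2=2\pi\hat\beta^2/\log\varepsilon^{-1}$, so that
$\kappa_L=\beta^2/(1-\hat\beta^2)$. A transition at $\hat\beta=1$ was found in
\cite{CSZ17}. For flat initial data and times of order $L^2$, tightness was proved in
\cite{CD20} for small $\hat\beta$. Edwards--Wilkinson fluctuations were proved in
\cite{G20} for small $\hat\beta$ and in \cite{CSZ20} for all $\hat\beta<1$. Regular
macroscopic initial profiles were treated in \cite{NN23}. Condition \eqref{eq:regime}
also allows $\hat\beta\uparrow1$, as long as
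$(1-\hat\beta^2)\log\varepsilon^{-1}\to\infty$. In this quasi-critical regime, Gaussian
fluctuations for the lattice analogue of $u$ were obtained in \cite{CCR25}. For
$L\asymp\Lambda$ one finds the stochastic heat flow \cite{CSZ23}, and the recent paper
\cite{B+26} constructs its renormalized logarithm for bounded initial data and shows
that it is not Gaussian. One therefore does not expect Theorem~\ref{th:general} to
extend to $L\asymp\Lambda$.

All these theorems concern times $t=O(\Lambda^2)$, and to our knowledge no scaling
limit was known for the steady states of \eqref{eq:KPZ}. For the anisotropic KPZ
equation the weak coupling limit is known at stationarity \cite{CET23}, but there the
invariant measure is exactly Gaussian. For the ergodic theory on a fixed torus we refer
to \cite{GK24}.

\subsection{Interfaces without tilt}

When there is no tilt, only constants need to be factored out, and we can also identify
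the dynamics.

\begin{theorem}[Stationary Edwards--Wilkinson fluctuations]\label{th:flat}
Assume \eqref{eq:regime} and let $t_0\ge L^2\kappa_L^{-7}$ be arbitrary. Suppose that
either
\begin{itemize}
\item[(a)] $h_0\equiv0$, or
\item[(b)] $h_0$ is a steady state and $h_0(x)/|x|\to0$ as $|x|\to\infty$, almost
surely.
\end{itemize}
Then, for all $\tau_1,\dots,\tau_m\ge0$ and $\phi_1,\dots,\phi_m\in\cD_0$,
\[
 \big(\mathfrak h(t_0+\tau_kL^2,\phi_k)\big)_{k\le m}\ \xrightarrow{\ d\ }\
 \big(v(\tau_k,\phi_k)\big)_{k\le m},
\]
and the means and covariances converge as well.
\end{theorem}

\begin{remark}
In case (b) the law of the left hand side does not depend on $t_0$. In case (a) the
convergence is uniform in $t_0$. It therefore passes to any limit point, as
$t_0\to\infty$ at fixed $\beta$, of these laws or of their time averages. This is how
stationary solutions are constructed in \cite{D20}. Together with \cite{CSZ20}, it shows
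that the long-time limit and the weak coupling limit commute for every $\hat\beta<1$.
\end{remark}

\begin{remark}
The convergence of variances says that
$\Var\langle h(t_0,\cdot),\phi\rangle_L\sim
\kappa_L(2\pi)^{-2}\int|\hat\phi(k)|^2|k|^{-2}\dd k$.
This is the weak form of the following law for the stationary structure factor:
\[
 \mathcal S(k)\sim\frac{2\pi}{|k|^2\log(|k|\Lambda)},\qquad \Lambda^{-1}\ll|k|\ll1 .
\]
\end{remark}

\subsection{Outline}
\begin{itemize}
\item Section~\ref{sec:steps} splits the height into contributions from different time
scales and reduces both theorems to five propositions.
\item Section~\ref{sec:mom} contains moment bounds for the partition function of a
single block of time.
\item Section~\ref{sec:unif} proves the estimates that are uniform in time and in the
initial condition.
\item Section~\ref{sec:proofs} proves the five propositions.
\item Appendix~\ref{sec:app} proves a fourth moment bound.
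\end{itemize}

\section{Proof steps and main ideas}\label{sec:steps}

We write $u(t,x)$ as a product of factors, one for each block of past times. A factor
depends on the earlier history only through a probability measure, the law of the
position of a polymer. The main task is to show that this measure is nearly Gaussian,
whatever happened before. Each factor can then be replaced by a local function of the
noise.

Several tools are borrowed. The removal of local factors by spatial averaging, and the
linearization of the logarithm with the help of negative moments, are from
\cite{CSZ20}. Products of independent blocks were used in \cite{CD24,GT26}, and
\cite{B+26} compares different endpoint laws evolved in the same noise. The estimates
that give access to infinite times are those of Section~\ref{sec:unif}, which involve
only normalized measures.

\subsection{Blocks and their local approximation}

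For a time scale $0\le r<\Lambda^2$ put $\kappa(r):=4\pi/\log(\Lambda^2/(r\vee1))$.
Thus $\kappa(L^2)=\kappa_L$ and $\kappa(0)=\beta^2$, and
\begin{equation}\label{eq:slow}
 \frac1{\kappa(\sigma)}-\frac1{\kappa(r)}=\frac1{4\pi}\log\frac{r\vee1}{\sigma\vee1}.
\end{equation}
In particular, multiplying $r$ by a fixed power of $\kappa(r)$ changes $\kappa(r)$ by a
factor $1+o(1)$ as $\kappa(r)\to0$.

By ``$\kappa(r)$ is small'' we mean that it is below a constant depending only on $j$.
Constants $C$ may depend on $j$, on the test functions and on the $\tau_k$. They never
depend on $\beta$, $L$, $h_0$, the scales or the observation time. For a random
variable, $\|\cdot\|_p$ is the norm in $L^p(\bbP)$. We write $\E$ for expectation over
Brownian paths.

Fix an observation time $t$ and count time backwards from it. Let $\cF_r$ be generated
by $h_0$ and the noise up to time $t-r$. A \emph{block} is a pair $(\sigma,r)$ with
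$0\le\sigma<r\le t$. It is \emph{regular} if $\kappa(r)$ is small and
$\kappa(\sigma)\ge\kappa(r)/2$. It is \emph{short} if $\kappa(r)$ is small and
$r\le2(\sigma\vee1)$. Short blocks are regular. For a path $\omega$ let
\[
 e_{\sigma,r}(\omega):=\exp\Big\{\beta\int_\sigma^r(j*\xi)(t-s,\omega_s)\,\dd s
 -\tfrac12\beta^2R(0)(r-\sigma)\Big\},
\]
so that $u(t,x)=\E[e_{0,t}(B)\,e^{h_0(B_t)}\mid B_0=x]$ for a standard Brownian motion
$B$. We always use jointly measurable versions. Define
\[
 U_r(x):=P_ru(t-r,\cdot)(x),\qquad
 \mu_r^x(\dd y):=\frac{g_r(y-x)\,u(t-r,y)}{U_r(x)}\,\dd y,\qquad
 \theta_r(x):=\nabla\log U_r(x).
\]
Then $U_0=u(t,\cdot)$, and $U_r$ is smooth for $r>0$. For a finite signed measure $\nu$
put
\[
 Z^x_{\sigma,r}(\nu):=\int\nu(\dd y)\,\E\big[e_{\sigma,r}(B)\mid B_0=x,\ B_r=y\big].
\]
The Markov property gives
\begin{equation}\label{eq:markov}
 U_\sigma(x)=U_r(x)\,Z^x_{\sigma,r}(\mu^x_r),
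\end{equation}
and more precisely, for $\sigma>0$ and $f\ge0$,
\begin{equation}\label{eq:markov2}
 Z^x_{\sigma,r}(\mu^x_r)\int f\,\dd\mu_\sigma^x
 =\int\mu_r^x(\dd y)\,\E\big[e_{\sigma,r}(B)f(B_\sigma)\mid B_0=x,\ B_r=y\big].
\end{equation}

For $\theta\in\R^2$ we introduce the local field
\[
 V^\theta_{\sigma,r}(x):=Z^x_{\sigma,r}\big(g_r(y-x-r\theta)\,\dd y\big).
\]
It is the average of $e_{\sigma,r}$ over a Brownian motion with drift $\theta$ started
at $x$. The noise $\xi(t-s,y+s\theta)$ has the same law as $\xi(t-s,y)$. By this
\emph{shear invariance}, the joint law of the variables $V^\theta_{\sigma,r}(x)$, over
all $\sigma,r,x$, does not depend on $\theta$.

\begin{proposition}\label{prop:block}
Let $(\sigma,r)$ be regular, let $\kappa(r)^{-1}\le\rho/r\le\kappa(r)^{-10}$ and let
$t\ge2\rho$. Let $\theta$ be an $\cF_\rho$-measurable vector such that
\begin{equation}\label{eq:spread}
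 \bbE\int|y-x-\rho\,\theta|^2\,\mu_\rho^x(\dd y)\le D\rho .
\end{equation}
Then, with a constant depending only on $D$ and $j$,
\[
 \big\|\log U_\sigma(x)-\log U_r(x)-\log V^\theta_{\sigma,r}(x)\big\|_2
 \le C_D\,\kappa(r)^{3/4}.
\]
\end{proposition}

The error is smaller than the size $\sqrt{\kappa_L}$ of the fluctuations, with enough
room to sum over many blocks.

\subsection{Decomposition of the height}

Let $t=t_0+\tau L^2$ with $\tau\ge0$ fixed, and put
\[
 \delta:=\max\{\kappa_L^{1/20},L^{-1}\}.
\]
We construct a family $\cB(\tau)$ of consecutive short blocks. Its \emph{central}
blocks are
\begin{equation}\label{eq:central}
 (\sigma,\sigma+\delta L^2),\qquad \sigma=(\tau-i\delta)L^2,\qquad
 i\in\mathbb Z,\quad \delta\le\tau-i\delta\le1/\delta .
\end{equation}
Above them we add blocks $(r,2r)$, until we first reach a point
$S\ge L^2\kappa_L^{-5}$. Below them we add blocks $(r/2,r)$, until we first reach a
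point $r_*\le\max\{L^2\kappa_L^3,2\}$. If $L^2\kappa_L^3<2$, we also add the block
$(0,r_*)$ and then reset $r_*:=0$.

The family $\cB(\tau)$ tiles $[r_*,S]$ and has at most $C\kappa_L^{-1/10}$ blocks.
Uniformly over them,
\begin{equation}\label{eq:range}
 \tfrac12L^2\kappa_L^3\le r\le2L^2\kappa_L^{-5},\qquad \kappa(r)=(1+o(1))\,\kappa_L .
\end{equation}
We split the height into large, intermediate and small scales:
\begin{equation}\label{eq:decomp}
 h(t,\cdot)=\log U_S+\big(\log U_{r_*}-\log U_S\big)+\big(\log U_0-\log U_{r_*}\big).
\end{equation}
The first term contains the remote past. It is almost affine on the scale $L$.

\begin{proposition}\label{prop:large}
In the setting of Theorem~\ref{th:general},
$\|\langle\log U_S,\phi\rangle_L\|_1\le C\kappa_L^5$ for $\phi\in\cD_1$. In the setting
of Theorem~\ref{th:flat}, $\|\langle\log U_S,\phi\rangle_L\|_2\le C\kappa_L^{5/2}$ for
$\phi\in\cD_0$.
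\end{proposition}

The last term of \eqref{eq:decomp} need not be small at a given point, but it
disappears under spatial averaging.

\begin{proposition}\label{prop:small}
In both settings,
$\|\langle\log U_0-\log U_{r_*},\phi\rangle_L\|_2\le C\kappa_L^{3/4}$ for
$\phi\in\cD_0$.
\end{proposition}

The middle term can be linearized.

\begin{proposition}\label{prop:middle}
Let $\rho:=2L^2\kappa_L^{-6}$. Put $\theta:=\theta_\rho(0)$ in the setting of
Theorem~\ref{th:general} and $\theta:=0$ in that of Theorem~\ref{th:flat}. Then, for
$\phi\in\cD_0$,
\[
 \Big\|\Big\langle\log U_{r_*}-\log U_S
 -\sum_{(\sigma,r)\in\cB(\tau)}(V^\theta_{\sigma,r}-1),\ \phi\Big\rangle_L\Big\|_2
 =o(\sqrt{\kappa_L}).
\]
\end{proposition}

We are left with a sum of independent terms.

\begin{proposition}\label{prop:clt}
For $\phi\in\cD_0$ let
$Y(\tau,\phi):=\kappa_L^{-1/2}\sum_{(\sigma,r)\in\cB(\tau)}
\langle V^0_{\sigma,r}-1,\phi\rangle_L$, with observation time $t_0+\tau L^2$. The
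finite-dimensional distributions and the covariances of $Y$ converge to those of $v$.
\end{proposition}

These propositions imply both theorems. In the setting of Theorem~\ref{th:flat} they
give $\mathfrak h(t_0+\tau L^2,\phi)-Y(\tau,\phi)\to0$ in $L^2$, and $Y$ is centered.
For Theorem~\ref{th:general} take $\tau=0$. The same approximation then holds in $L^1$,
with $V^\theta$ in place of $V^0$. Since $\rho\ge S$, the vector $\theta$ is
independent of the noise in the blocks of $\cB(0)$. By shear invariance, the
approximating variable has the law of $Y(0,\phi)$.

\section{Moment bounds}\label{sec:mom}

In this section $\nu$ is deterministic and we omit the superscript $x$. Later we apply
the results conditionally on $\cF_r$.

\subsection{Second moment}

Let $X$ be the difference of two independent Brownian motions started at the origin.
Its generator is $\Delta$. Put
\[
 H:=-\Delta-\beta^2R,\qquad M_s:=e^{-sH}1,\qquad \Gamma_s:=(s^{-1}-\Delta)^{-1},
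\]
and
\[
 \Psi_s:=\frac1s\int_0^\infty e^{-s'/s}M_{s'}\,\dd s'
 =\sum_{n\ge0}(\beta^2\Gamma_sR)^n1 ,
\]
where in the last sum $R$ acts by multiplication.

\begin{lemma}\label{lem:free}
Let $\kappa(s)$ be small. For all $w,a\in\R^2$,
\begin{equation}\label{eq:khas}
 \beta^2\,\E\Big[\exp\Big\{\beta^2\int_0^sR(w+as'+X_{s'})\,\dd s'\Big\}\Big]
 \le2\kappa(s).
\end{equation}
If $s\ge1$, then
\begin{equation}\label{eq:Psi}
 \beta^2\|\Psi_s\|_\infty\le2\kappa(s),\qquad
 \big\|\beta^2\sqrt R\,\Gamma_s\sqrt R\,\big\|_{L^2\to L^2}
 \le1-\frac{\beta^2}{2\kappa(s)} .
\end{equation}
Moreover $\beta^2M_s(w)/\kappa(s)\to1$ as $\kappa(s)\to0$, uniformly for $|w|\le1$.
\end{lemma}

\begin{proof}
We have $P_{2s'}R\le\min\{\|R\|_\infty,(4\pi s')^{-1}\}$ everywhere, and
$P_{2s'}R\ge e^{-1/s'}(4\pi s')^{-1}$ on the unit ball. Put
$q:=\frac1{4\pi}\log(s\vee1)=\beta^{-2}-\kappa(s)^{-1}$. Then
$\int_0^s\|P_{2s'}R\|_\infty\dd s'\le q+C$. Expanding the exponential and using the
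Markov property, we bound the left hand side of \eqref{eq:khas} by
\[
 \beta^2\sum_{n\ge0}\big(\beta^2(q+C)\big)^n=\frac1{\kappa(s)^{-1}-C}.
\]
This proves \eqref{eq:khas} and the upper bound in the last claim.

For $s\ge1$, the function $\Gamma_sR$ is at most $q+C$ everywhere, and at least $q-C$
on the unit ball, which contains the support of $R$. Summing the geometric series gives
the first bound in \eqref{eq:Psi}, and also $\beta^2\Psi_s=(1+o(1))\kappa(s)$ on the
unit ball. Schur's test with the function $\sqrt R$ bounds the operator norm in
\eqref{eq:Psi} by $\beta^2(q+C)$, which suffices.

For the lower bound on $M_s$ let $\bar s:=s\kappa(s)$, so that
$\kappa(\bar s)\sim\kappa(s)$. If $\bar s<1$, use $M_s\ge1$. Otherwise use
$\Psi_{\bar s}\le M_s+2e^{-s/2\bar s}\,\Psi_{2\bar s}$, which holds because $M$
increases in time.
\end{proof}

Averaging over the noise gives
$\bbE[Z_{\sigma,r}(\nu)^2]=\iint G_{\sigma,r}(y-y')\,\nu(\dd y)\nu(\dd y')$, where
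\begin{equation}\label{eq:G}
 G_{\sigma,r}(w):=\E\Big[e^{\beta^2\int_\sigma^rR(X_s)\dd s}\,\Big|\,X_r=w\Big]
 =\frac{(e^{-(r-\sigma)H}g_{2\sigma})(w)}{g_{2r}(w)} .
\end{equation}
We use two energies, a logarithmic one for probability measures and the Coulomb energy
for measures of total mass zero:
\[
 \ell_r(w):=\log\Big(1+\frac r{1+|w|^2}\Big),\quad
 I_r(\nu):=\iint\ell_r(y-y')\,\nu(\dd y)\nu(\dd y'),\quad
 \cE(\nu):=\int\frac{|\hat\nu(k)|^2}{|k|^2}\,\dd k .
\]
Here $\hat\nu(k)=\int e^{ik\cdot y}\nu(\dd y)$.

\begin{lemma}\label{lem:second}
Let $0\le\sigma<r$, let $\kappa(r)$ be small and put $b:=\kappa(r)^2/\kappa(\sigma)$.
Then
\begin{equation}\label{eq:Gbound}
 0\le G_{\sigma,r}(w)-1\le Cb\,\Big(\ell_r(w)+\log\frac{1+r}{1+\sigma}\Big).
\end{equation}
If $\nu$ has total mass zero, then
\begin{equation}\label{eq:coulomb}
 \bbE[Z_{\sigma,r}(\nu)^2]\le Cb\,\cE(\nu).
\end{equation}
\end{lemma}

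\begin{proof}
\emph{Step 1.} We show that, for $\sigma<s\le r$,
\begin{equation}\label{eq:Gball}
 \beta^2G_{\sigma,s}(w)\le Cb\qquad\text{for a.e. }|w|\le1 .
\end{equation}
By monotone convergence we may take $\sigma>0$. For $s\le4$ we have
$G_{\sigma,s}\le C$, and $\beta^2\le b$. So let $s>4$, in which case
$1/g_{2s}(w)\le Cs$. If $\sigma\ge s/2$, then
$e^{-(s-\sigma)H}g_{2\sigma}\le Cs^{-1}M_s$ and \eqref{eq:khas} applies.

Suppose that $\sigma<s/2$, and put $s':=(s-\sigma)/2\in[s/4,s/2]$. The norm bound in
\eqref{eq:Psi}, at scale $2s$, implies $H\ge-1/(2s)$. For $\lambda\ge-1/(2s)$ we have
$e^{-s'\lambda}\le C/(1+s\lambda)$. For $0\le f\in L^1\cap L^2$ we have
$(H+s^{-1})^{-1}f=\Gamma_s\tilde f$, where $\tilde f:=\sum_n(\beta^2R\Gamma_s)^nf$ has
integral $\langle f,\Psi_s\rangle$. The convolution kernel of $\Gamma_s$ has $L^2$ norm
$\sqrt{s/4\pi}$. The spectral theorem therefore gives
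\[
 \|e^{-s'H}f\|_{L^2}\le\frac Cs\,\|(H+s^{-1})^{-1}f\|_{L^2}
 \le\frac C{\sqrt s}\,\langle f,\Psi_s\rangle .
\]
Apply this to both factors of $\langle e^{-s'H}f,e^{-s'H}g_{2\sigma}\rangle$. Since $f$
is arbitrary,
\[
 e^{-(s-\sigma)H}g_{2\sigma}\le\frac Cs\,\|\Psi_s\|_\infty\,
 \langle g_{2\sigma},\Psi_s\rangle\qquad\text{a.e.}
\]
By \eqref{eq:Psi}, $\Psi_s=1+\beta^2\Gamma_s(R\Psi_s)\le1+2\kappa(s)\Gamma_sR$. Also
$\langle g_{2\sigma},\Gamma_sR\rangle\le C+\frac1{4\pi}\log\frac s{\sigma\vee1}$. By
\eqref{eq:slow} we get
$\langle g_{2\sigma},\Psi_s\rangle\le C\kappa(s)/\kappa(\sigma)$, and \eqref{eq:Gball}
follows.

\emph{Step 2.} Put $F_s:=\beta^2R\,G_{\sigma,s}$, so that $0\le F_s\le CbR\le Cb\,g_1$.
Given $X_r=w$, the variable $X_s$ is Gaussian with mean $sw/r$ and variance
$a_s:=2s(r-s)/r$ in each coordinate. Differentiating the exponential in \eqref{eq:G}
with respect to the upper limit of the integral, we obtain
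\begin{equation}\label{eq:duhamel}
 G_{\sigma,r}(w)-1=\int_\sigma^r(F_s*g_{a_s})(sw/r)\,\dd s .
\end{equation}
The integrand is at most $Cb/(1+a_s+|sw/r|^2)$. This is at most $Cb/(1+s)$ for
$s\le r/2$, and at most $Cb/(1+r-s+|w|^2)$ for $s\ge r/2$. Integration gives
\eqref{eq:Gbound}.

If $\nu$ has mass zero, we may replace $G$ by $G-1$ in the formula for the second
moment. We write \eqref{eq:duhamel} in Fourier variables, use $|\hat F_s|\le Cb$ and
rescale the frequency by $s/r$:
\[
 \bbE[Z_{\sigma,r}(\nu)^2]\le Cb\int|\hat\nu(k)|^2
 \int_0^r\frac{r^2}{s^2}\,e^{-|k|^2(r^2/s-r)}\,\dd s\,\dd k .
\]
The inner integral equals $|k|^{-2}$.
\end{proof}

We record two consequences of \eqref{eq:Gbound} and \eqref{eq:slow}. If $\sigma>0$,
then
\begin{equation}\label{eq:Gcrude}
 G_{\sigma,r}(w)\le C\,\big(1+\log(r/\sigma)\big)^2\,\big(1+\ell_r(w)\big).
\end{equation}
If the block is regular, then $b\le2\kappa(r)$ and
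$\log\frac{1+r}{1+\sigma}\le C/\kappa(r)$. Hence, for a probability measure $\nu$,
\begin{equation}\label{eq:regular}
 \bbE[Z_{\sigma,r}(\nu)^2]\le C\,(1+I_r(\nu)).
\end{equation}

\subsection{Negative moments via Gaussian convexity}

We need negative moments that grow only polynomially with the second moment. The use of
Ehrhard's inequality for lower tails of convex functions is due to Paouris and Valettas
\cite{PV18}. Moment comparisons of this kind for polymers were obtained by Liu and Xie
\cite{LX26}. We include the short proof of the version we use.

\begin{lemma}\label{lem:neg}
Let $\nu$ be a probability measure and let $Z=Z_{\sigma,r}(\nu)$ satisfy
$\bbE[Z^2]\le K$. Then $\bbE[Z^{-p}]\le(2K)^{C_p}$ for every $p>0$.
\end{lemma}

\begin{proof}
We condition on finitely many coordinates of $\xi$ in an orthonormal basis. By
martingale convergence and Fatou's lemma, it is enough to treat the resulting variable.
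Thus we may assume that $f=\log Z$ is a finite convex function of a standard Gaussian
vector, with $\bbE[Z]=1$ and $\bbE[Z^2]\le K$. We may also assume that $f$ is not
constant, so that it is unbounded above.

Let $\Phi$ be the standard normal distribution function. Ehrhard's inequality
\cite{E83} states that $\Phi^{-1}$ of the Gaussian measure is concave under Minkowski
combinations of convex sets. Hence $F(z):=\Phi^{-1}(\bbP(f\le z))$ is concave.

Put $a:=\sqrt{2\log4K}>1$. The Paley--Zygmund inequality gives
$\bbP(Z>\frac12)\ge1/(4K)$, so $F(-\log2)\le a$. Markov's inequality gives
$F(z_1)\ge2a$ for $z_1:=-\log(1-\Phi(2a))\le Ca^2$. By concavity,
\[
 F(-\log2-z)\le a-\frac z{Ca}\qquad(z\ge0).
\]
So $-f$ is stochastically dominated by $Ca(a+|N|)$, with $N$ standard normal. It
follows that $\bbE[e^{-pf}]\le e^{C_pa^2}$.
\end{proof}

A Gaussian measure of variance $r$ has $I_r\le C$. By \eqref{eq:regular} and the
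inequality $|\log z|^p\le C_p(z+z^{-1})$, every regular block satisfies
\begin{equation}\label{eq:Vneg}
 \|1/V^\theta_{\sigma,r}(x)\|_p+\|\log V^\theta_{\sigma,r}(x)\|_p\le C_p
 \qquad(p<\infty).
\end{equation}

\subsection{Fourth moment}

The following bound is proved in Appendix~\ref{sec:app}.

\begin{lemma}\label{lem:fourth}
For a short block, $\|V^\theta_{\sigma,r}(x)-1\|_4\le C\sqrt{\kappa(r)}$.
\end{lemma}

It allows us to linearize the logarithm of $V=V^\theta_{\sigma,r}(x)$. For
$V\ge\frac12$ we have $|\log V-(V-1)|\le C(V-1)^2$. For $V<\frac12$ the left hand side
is at most $|\log V|$, and this event has probability at most $C\kappa(r)^2$. By
H\"older's inequality and \eqref{eq:Vneg} with $p=8$,
\begin{equation}\label{eq:linear}
 \|\log V-(V-1)\|_2\le C\kappa(r)^{3/4}\qquad\text{for short blocks.}
\end{equation}

\section{Bounds uniform in time and in the initial condition}\label{sec:unif}

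We show that $\mu_r^x$ is neither too concentrated nor too spread out.

\subsection{Logarithmic energy}

The initial condition may be close to a point mass, so at first $I_r(\mu_r^x)$ can be as
large as $\log r$. We show that the evolution over a block replaces this energy,
roughly, by its logarithm. Iteration then removes all dependence on the past. Put
\[
 J_r:=\iint\Big(1+\frac{\sqrt r}{|y-y'|}\Big)\,\mu_r^x(\dd y)\,\mu_r^x(\dd y').
\]

\begin{proposition}\label{prop:energy}
Let $r>0$, let $\kappa(r)$ be small and let $t\ge2r$. Then $\|I_r(\mu_r^x)\|_p\le C_p$
for all $1\le p<\infty$, and $\|J_r^{1/2}\|_q\le C_q$ for all $1\le q<2$.
\end{proposition}

\begin{proof}
Write $K_s:=1+I_s(\mu_s^x)$. Let $r'=r+T$ with $0<T\le r$ and $r'\le t$, and put
\[
 Z:=Z^x_{r,r'}(\mu^x_{r'}),\qquad A:=Z^2J_r,\qquad f(z):=1+\sqrt r/|z| .
\]
By \eqref{eq:markov2},
\[
 \bbE[A\mid\cF_{r'}]=\iint\frac{e^{-TH}(g_{2r}f)}{g_{2r'}}(y-y')\,
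 \mu^x_{r'}(\dd y)\,\mu^x_{r'}(\dd y').
\]
We have
\[
 g_{2r}f\le2g_{2r}+C\int_0^rg_{2\sigma}\,\frac{\dd\sigma}{\sqrt{\sigma r}} .
\]
Indeed, for $|z|\ge\sqrt r$ the first term suffices, and for $|z|<\sqrt r$ it suffices
to integrate over $\sigma\in[|z|^2/2,|z|^2]$. For $0<\sigma\le r$, relations
\eqref{eq:G} and \eqref{eq:Gcrude} give
\[
 \frac{e^{-TH}g_{2\sigma}}{g_{2r'}}
 =G_{\sigma,\sigma+T}\,\frac{g_{2(\sigma+T)}}{g_{2r'}}
 \le C\,\frac rT\,\big(1+\log(2r/\sigma)\big)^2\,(1+\ell_{r'}).
\]
Integrating in $\sigma$, we find
\begin{equation}\label{eq:A}
 \bbE[A\mid\cF_{r'}]\le N:=C\,\frac rT\,K_{r'},
\end{equation}
where we take $C\ge2$. Since $Z^2\le A$, Lemma~\ref{lem:neg} gives
$\bbE[Z^{-p}\mid\cF_{r'}]\le N^{c_p}$ for some constants $c_p$.

Now $\ell_r\le2\log f$, so Jensen's inequality yields
\[
 I_r(\mu_r^x)\le2\log(AZ^{-2})
 \le C\log N+2\log_+(A/N)+2\log_+(Z^{-2}/N^{c_2}).
\]
The arguments of the last two logarithms have mean at most one, so these terms have
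bounded moments of every order. Since $C\log z\le C'+z/2$ for $z\ge1$,
\begin{equation}\label{eq:recursion}
 \|K_r\|_p\le C_p+C\log(r/T)+\tfrac12\|K_{r'}\|_p .
\end{equation}
We apply this along the scales $s_n:=(2-2^{-n})r$ and obtain
\[
 \|K_{s_n}\|_p\le C_p(1+n)+\tfrac12\|K_{s_{n+1}}\|_p .
\]
For every $n$ there is the deterministic bound $K_{s_n}\le1+\log(1+2r)$. We can
therefore iterate indefinitely, which gives $\|K_{s_0}\|_p+\|K_{s_1}\|_p\le C_p$. This
proves the first claim.

With $r'=s_1$ we now have $\bbE[A]\le C$ and $\|Z^{-1}\|_p\le C_p$. The second claim
follows from $J_r^{1/2}=A^{1/2}Z^{-1}$ and H\"older's inequality.
\end{proof}

Combining this with \eqref{eq:markov}, \eqref{eq:regular} and Lemma~\ref{lem:neg}, we
get, for every regular block with $t\ge2r$,
\begin{equation}\label{eq:Uneg}
 \|U_r(x)/U_\sigma(x)\|_p+\|\log U_\sigma(x)-\log U_r(x)\|_p\le C_p\qquad(p<\infty).
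\end{equation}

\subsection{Spread and local slope}

The measure $\mu_r^x$ has mean $x+r\theta_r(x)$. Stationarity in space determines its
average spread around this mean exactly. The lower bound on $\nabla\theta_r$ below is
the Li--Yau--Hamilton inequality \cite{H93} in flat space.

\begin{lemma}\label{lem:slope}
For admissible $h_0$ and $0<r\le t$, we have $\nabla\theta_r\ge-r^{-1}\mathrm{Id}$ and
\[
 \bbE\int|y-x-r\theta_r(x)|^2\mu_r^x(\dd y)=2r,\qquad
 \bbE|\theta_r(x)-\theta_r(0)|\le\frac{C|x|}r .
\]
\end{lemma}

\begin{proof}
Differentiating twice shows that $r^2\nabla\theta_r(x)+r\,\mathrm{Id}$ is the
covariance matrix of $\mu^x_r$. This gives the lower bound.

The field $\theta_r=(\theta^1,\theta^2)$ is stationary in space, and
$\partial_i\theta^i$ is bounded below. By the ergodic theorem,
$n^{-1}(\theta^i(ne_i)-\theta^i(0))$ converges almost surely to a conditional
expectation of $\partial_i\theta^i(0)$, which a priori may be $+\infty$. By
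stationarity it also converges to zero in probability. Hence
$\bbE[\partial_i\theta^i(0)]=0$, and the trace of the covariance matrix has mean $2r$.
A nonnegative matrix has norm at most its trace, so $\bbE|\nabla\theta_r(x)|\le C/r$.
The last claim follows by integrating along a segment.
\end{proof}

In the setting of Theorem~\ref{th:flat} we can also bound the slope itself. The reason
is that a large local slope would make the interface grow too fast.

\begin{lemma}\label{lem:notilt}
Assume (a) or (b) of Theorem~\ref{th:flat}. If $r>0$, $\kappa(r)$ is small and
$t\ge3r$, then
\[
 \bbE\int|y-x|^2\,\mu_r^x(\dd y)\le Cr,\qquad\text{and hence}\qquad
 \|\theta_r(x)\|_2\le\frac C{\sqrt r}.
\]
\end{lemma}

\begin{proof}
By translation invariance take $x=0$. Put $a(s):=\log P_ru(s,\cdot)(0)$. Since
$g_{2r}(y)/g_r(y)=\frac12e^{|y|^2/4r}$,
\[
 a(t)-a(t-r)=\log\frac{P_ru(t,\cdot)(0)}{P_{2r}u(t-r,\cdot)(0)}
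 +\log\int\tfrac12e^{|y|^2/4r}\,\mu_r^0(\dd y).
\]
The first term is $\log U_r(0)-\log U_{2r}(0)$ for the observation time $t+r\ge4r$. By
\eqref{eq:Uneg} it is bounded in $L^1$. By Jensen's inequality the second term is at
least $(4r)^{-1}\int|y|^2\mu_r^0(\dd y)-\log2$. So $a(t)-a(t-r)$ has an integrable
negative part, and it remains to prove that
\begin{equation}\label{eq:growth}
 \bbE[a(t)-a(t-r)]\le0 .
\end{equation}

In case (a), each $a(s)$ is integrable. Indeed $\bbE[e^{a(s)}]=1$, and Jensen's
inequality in the Feynman--Kac formula bounds $a(s)$ from below by a Gaussian variable.
The conditional expectation of $e^{a(t)}$, given the noise in the time interval
$[r,t]$, has the law of $e^{a(t-r)}$. Now \eqref{eq:growth} follows from Jensen's
inequality.

In case (b), the increments $a(t+nr)-a(t+(n-1)r)$, $n\ge0$, form a stationary sequence.
By the ergodic theorem, $a(t+nr)/n$ converges almost surely to a limit in
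$(-\infty,\infty]$ whose mean is the left hand side of \eqref{eq:growth}. Since $h_0$
is sublinear,
\[
 \bbE\big[e^{a(t+nr)}\mid h_0\big]=P_{t+(n+1)r}\,e^{h_0}(0)\le e^{o(n)}
 \qquad\text{almost surely.}
\]
By Markov's inequality, the limit is at most zero.
\end{proof}

\section{Convergence to the Gaussian free field}\label{sec:proofs}

We now prove the five propositions of Section~\ref{sec:steps}.

\subsection{Proof of Proposition~\ref{prop:block}}

Take $x=0$ and omit it from the notation. Write $\kappa=\kappa(r)$ and
$\gamma(\dd y)=g_r(y-r\theta)\dd y$. Constants may depend on $D$. The main point is
that
\begin{equation}\label{eq:close}
 \big\|\cE(\mu_r-\gamma)^{1/2}\big\|_q\le C_q\sqrt\kappa\,\log(1/\kappa)
 \qquad(1\le q<2).
\end{equation}

Put $Z:=U_r/U_\rho$, $m:=Z\mu_r$ and $\bar m:=\bbE[m\mid\cF_\rho]$. The block
$(r,\rho)$ is regular, so $Z^{-1}$ has bounded moments of every order by
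\eqref{eq:Uneg}. By \eqref{eq:markov2}, $\bar m$ is the convolution of $g_{r-r^2/\rho}$
with the image of $\mu_\rho$ under $y\mapsto ry/\rho$. The measure $\gamma$ is the
convolution of $g_{r-r^2/\rho}$ with $g_{r^2/\rho}(\cdot-r\theta)$. Hence
\eqref{eq:spread} gives
\begin{equation}\label{eq:bias}
 \bbE\big|\hat{\bar m}(k)-\hat\gamma(k)\big|^2\le C\,\frac{r^2}\rho\,|k|^2e^{-r|k|^2/2},
 \qquad \bbE\int|z-r\theta|^2\,m(\dd z)\le Cr .
\end{equation}
Again by \eqref{eq:markov2}, the conditional variance of $\hat m(k)$ equals
\[
 \iint\E\Big[\big(e^{\beta^2\int_r^\rho R(X_s)\dd s}-1\big)\,e^{ik\cdot X_r}
 \,\Big|\,X_\rho=y-y'\Big]\,\mu_\rho(\dd y)\,\mu_\rho(\dd y').
\]
This is largest at $k=0$, where $\hat m(0)=Z$. By \eqref{eq:Gbound} and
Proposition~\ref{prop:energy} at scale $\rho$,
\begin{equation}\label{eq:var}
 \bbE\big|\hat m(k)-\hat{\bar m}(k)\big|^2\le\bbE[(Z-1)^2]\le C\kappa\log(1/\kappa).
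\end{equation}

We split $\cE(\mu_r-\gamma)=\cE_1+\cE_2+\cE_3$ according to the frequency.
\begin{itemize}
\item For $|k|\sqrt r<\kappa$ we use
$|\hat\mu_r-\hat\gamma|^2\le C|k|^2\big(r+\int|z-r\theta|^2\mu_r(\dd z)\big)$. This
gives
\[
 \cE_1\le C\kappa^2\Big(1+\frac1{rZ}\int|z-r\theta|^2\,m(\dd z)\Big).
\]
\item For $\kappa\le|k|\sqrt r\le1/\kappa$ we write
\[
 Z(\hat\mu_r-\hat\gamma)=(\hat m-\hat{\bar m})+(\hat{\bar m}-\hat\gamma)
 +(1-Z)\hat\gamma .
\]
By \eqref{eq:bias}, \eqref{eq:var} and $r/\rho\le\kappa$, we get
$\bbE[Z^2\cE_2]\le C\kappa\log^2(1/\kappa)$.
\item For $|k|\sqrt r>1/\kappa$ we have $|k|^{-2}\le\kappa\sqrt r/|k|$. For a
probability measure $\nu$ on the plane,
$\int|\hat\nu(k)|^2|k|^{-1}\dd k=2\pi\iint|y-y'|^{-1}\nu(\dd y)\nu(\dd y')$. Hence
$\cE_3\le C\kappa J_r$.
\end{itemize}
Now \eqref{eq:close} follows from \eqref{eq:bias}, Proposition~\ref{prop:energy} and
H\"older's inequality.

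Put $Z':=Z_{\sigma,r}(\mu_r)=U_\sigma/U_r$ and
$V:=Z_{\sigma,r}(\gamma)=V^\theta_{\sigma,r}$. Both $\mu_r$ and $\gamma$ are
$\cF_r$-measurable, so \eqref{eq:coulomb} gives
$\bbE[(Z'-V)^2\mid\cF_r]\le C\kappa\,\cE(\mu_r-\gamma)$. Moreover
\[
 |\log Z'-\log V|\le|Z'-V|\,(1/Z'+1/V).
\]
By \eqref{eq:close}, \eqref{eq:Vneg} and \eqref{eq:Uneg}, we conclude that
\[
 \|\log Z'-\log V\|_q\le C_q\,\kappa\log(1/\kappa)\quad(1\le q<2),\qquad
 \|\log Z'-\log V\|_4\le C .
\]
Interpolation, with $q$ close to $2$, gives the bound $C\kappa^{3/4}$ in $L^2$.\qed

\subsection{Proof of Proposition~\ref{prop:large}}

For $|y|\le CL$, Lemma~\ref{lem:slope} gives
\[
 \bbE\big|\log U_S(y)-\log U_S(0)-\theta_S(0)\cdot y\big|\le CL^2/S\le C\kappa_L^5 .
\]
A test function in $\cD_1$ annihilates affine functions, so the first claim follows. In
the setting of Theorem~\ref{th:flat}, Lemma~\ref{lem:notilt} gives
$\|\log U_S(y)-\log U_S(0)\|_2\le CL/\sqrt S$, which proves the second claim.\qed

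\subsection{Proof of Proposition~\ref{prop:small}}

We use positive association. Condition $V^\theta_{\sigma,r}(x)$, with deterministic
parameters, on the integrals of $\xi$ over finitely many disjoint boxes. Since $j\ge0$,
the result is an increasing function of independent variables. By Harris' inequality
and martingale convergence, the variables $V^\theta_{\sigma,r}(x)$ and their integrals
against nonnegative functions are associated. For associated variables $\zeta_a\in L^2$
and real Lipschitz functions $F,F'$, one has \cite{N80}, \cite[Theorem~1.5.3]{BS07}
\begin{equation}\label{eq:newman}
 |\Cov(F(\zeta),F'(\zeta))|\le\sum_{a,a'}\mathrm{Lip}_a(F)\,\mathrm{Lip}_{a'}(F')\,
 \Cov(\zeta_a,\zeta_{a'}),
\end{equation}
where $\mathrm{Lip}_a$ is the Lipschitz constant in the coordinate $a$.

If $r_*=0$ there is nothing to prove. Otherwise $r_*>1$ and
$\frac12L^2\kappa_L^3<r_*\le L^2\kappa_L^3$. Put $r_0:=r_*$ and write
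$\kappa_n:=\kappa(r_n)$. As long as $\kappa_n>2\beta^2$, define $r_{n+1}$ by
$\kappa(r_{n+1})=\kappa_n/2$. When this condition fails, put $r_{n+1}:=0$ and stop. The
blocks $(r_{n+1},r_n)$ are regular and tile $[0,r_*]$. By \eqref{eq:slow},
$r_{n+1}\le r_ne^{-4\pi/\kappa_n}$. Therefore
\begin{equation}\label{eq:geom}
 \kappa_n\le2^{-n}\kappa_L,\qquad \rho_n:=r_n/\kappa_n\le C4^{-n}L^2\kappa_L^2 .
\end{equation}

Fix one of these blocks, and put $\theta(x):=\theta_{\rho_n}(x)$ and
$V(x):=V^{\theta(x)}_{r_{n+1},r_n}(x)$. By Lemma~\ref{lem:slope}, condition
\eqref{eq:spread} holds with $D=2$. Also
$0\le\log(V\vee\kappa_n)-\log V\le\kappa_n/V$. Proposition~\ref{prop:block} and
\eqref{eq:Vneg} thus give
\begin{equation}\label{eq:trunc}
 \big\|\log U_{r_{n+1}}(x)-\log U_{r_n}(x)-\log(V(x)\vee\kappa_n)\big\|_2
 \le C\kappa_n^{3/4}.
\end{equation}

Now condition on $\cF_{\rho_n}$. By shear invariance, the conditional mean of
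$\log(V(x)\vee\kappa_n)$ does not depend on $x$, so it is annihilated by $\phi$. For
the covariance, note that the lines $s\mapsto x+s\theta(x)$ stay apart. Indeed
$\nabla\theta\ge-\rho_n^{-1}\mathrm{Id}$, so for $s\le r_n\le\rho_n/2$ the vector
\[
 w_s:=x-x'+s\,(\theta(x)-\theta(x'))
\]
satisfies $|w_s|\ge\frac12|x-x'|$. We differentiate the exponential below with respect
to the lower limit of the integral, and use \eqref{eq:khas} and $R\le Cg_1$:
\begin{align*}
 \Cov\big(V(x),V(x')\mid\cF_{\rho_n}\big)
 &=\E\Big[e^{\beta^2\int_{r_{n+1}}^{r_n}R(w_s+X_s)\dd s}\Big]-1\\
 &\le2\kappa_n\int_0^{r_n}P_{2s}R(w_s)\,\dd s
 \le C\kappa_n\int_0^{r_n}g_{2s+1}\Big(\frac{x-x'}2\Big)\dd s .
\end{align*}
The integral of the right hand side over $x'$ is at most $C\kappa_nr_n$. The function
$z\mapsto\log(z\vee\kappa_n)$ has Lipschitz constant $1/\kappa_n$, so \eqref{eq:newman}
yields
\[
 \big\|\langle\log(V\vee\kappa_n),\phi\rangle_L\big\|_2^2
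 \le\frac{C\,r_n}{\kappa_nL^2}=\frac{C\rho_n}{L^2}.
\]
Together with \eqref{eq:trunc}, this bounds the contribution of the block by
$C(\kappa_n^{3/4}+\sqrt{\rho_n}/L)$. We sum over $n$ using \eqref{eq:geom}.\qed

\subsection{Proof of Proposition~\ref{prop:middle}}

Let $(\sigma,r)\in\cB(\tau)$ and $|x|\le CL$. By \eqref{eq:range}, the scale $\rho$
eventually satisfies the assumptions of Proposition~\ref{prop:block}, and $t\ge3\rho$.
We claim that
\begin{equation}\label{eq:oneblock}
 \big\|\log U_\sigma(x)-\log U_r(x)-\log V^\theta_{\sigma,r}(x)\big\|_2
 \le C\kappa_L^{3/4}.
\end{equation}
In the setting of Theorem~\ref{th:flat}, condition \eqref{eq:spread} with $\theta=0$ is
Lemma~\ref{lem:notilt}, and \eqref{eq:oneblock} follows.

In the setting of Theorem~\ref{th:general}, consider the event
$\Omega:=\{|\theta_\rho(x)-\theta|\le\rho^{-1/2}\}\in\cF_\rho$. By
Lemma~\ref{lem:slope}, $\bbP(\Omega^c)\le CL/\sqrt\rho\le C\kappa_L^3$. Let $\theta'$
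equal $\theta$ on $\Omega$ and $\theta_\rho(x)$ on $\Omega^c$. By the same lemma,
$\theta'$ satisfies \eqref{eq:spread} with $D=3$, so \eqref{eq:oneblock} holds for
$\theta'$. Applying \eqref{eq:Vneg} conditionally on $\cF_\rho$, we see that replacing
$\theta'$ by $\theta$ costs at most $C\,\bbP(\Omega^c)^{1/2}$. This proves the claim.

By \eqref{eq:linear}, we may replace $\log V^\theta_{\sigma,r}$ by
$V^\theta_{\sigma,r}-1$ in \eqref{eq:oneblock}. Summing over the blocks and integrating
against $\phi$ gives a total error of at most
$C\kappa_L^{3/4-1/10}=o(\sqrt{\kappa_L})$.\qed

\subsection{Proof of Proposition~\ref{prop:clt}}

We work with thin independent time slices, as in \cite{CCR25}, and treat the dependence
in space by Newman's method \cite{N80}.

The field $V^0_{\sigma,r}$ is obtained by solving the stochastic heat equation over the
block from the initial datum $1$, and then applying $P_\sigma$. It\^o's isometry gives
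\begin{equation}\label{eq:ito}
 \Cov\big(V^0_{\sigma,r}(0),V^0_{\sigma,r}(x)\big)
 =\int_\sigma^r\big(g_{2s}*(\beta^2R\,M_{r-s})\big)(x)\,\dd s .
\end{equation}
By \eqref{eq:khas} and Young's inequality,
\[
 \Var\langle V^0_{\sigma,r},\phi\rangle_L
 \le2\kappa(r)\int_{\sigma/L^2}^{r/L^2}\|P_s\phi\|_{L^2}^2\,\dd s .
\]
For $\phi\in\cD_0$ we have $\hat\phi(0)=0$, and therefore
\begin{equation}\label{eq:decay}
 \|P_s\phi\|_{L^2}^2+\|\nabla P_s\phi\|_{L^2}^2\le C(1+s)^{-2}.
\end{equation}
Different blocks of $\cB(\tau)$ are independent. Those that are not central lie in
$[0,2\delta L^2]\cup[L^2/\delta,\infty)$, so they contribute $O(\delta)$ to the
variance of $Y(\tau,\phi)$. We discard them.

By linearity in $\phi$, it is enough to consider the central part $\tilde Y$ of a sum
$\sum_kY(\tau_k,\phi_k)$. The block with index $i$ in \eqref{eq:central} uses the noise
in the time interval $t_0+[(i-1)\delta L^2,i\delta L^2]$, whatever the value of $\tau$.
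Let $V_i$ be the field $V^0_{\delta L^2,2\delta L^2}$ built from this noise. Then
$V^0_{\sigma,\sigma+\delta L^2}=P_{\sigma-\delta L^2}V_i$, and so
$\tilde Y=\sum_i\int\eta_if_i$, where
\[
 \eta_i(x):=\frac{V_i(Lx)-1}{\sqrt{\kappa_L}},\qquad
 f_i:=\sum_k\mathbf 1_{\{\delta\le\tau_k-i\delta\le1/\delta\}}\,
 P_{\tau_k-(i+1)\delta}\,\phi_k .
\]
The $\eta_i$ are independent copies of a centered stationary field, and
$\|\eta_i(x)\|_4\le C$ by Lemma~\ref{lem:fourth}. By \eqref{eq:ito} and
Lemma~\ref{lem:free}, their covariance function $c\ge0$ satisfies
\begin{equation}\label{eq:c}
 \int c(x)\,\dd x=(1+o(1))\,\delta,\qquad \int|x|^2c(x)\,\dd x\le C\delta^2 .
\end{equation}
Here we used that $\kappa(s)\sim\kappa_L$ for $\kappa_L\delta L^2\le s\le\delta L^2$.
The $f_i$ are uniformly bounded. By \eqref{eq:decay},
$\delta\sum_i\|\nabla f_i\|_{L^2}^2\le C$, and Riemann summation gives
\[
 \delta\sum_i\|f_i\|_{L^2}^2\ \longrightarrow\
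 \Sigma^2:=\int_\R\Big\|\sum_k\mathbf 1_{\{s<\tau_k\}}P_{\tau_k-s}\phi_k\Big\|_{L^2}^2
 \dd s=\Var\sum_kv(\tau_k,\phi_k).
\]
Since $|\langle f,f(\cdot+x)\rangle-\|f\|_{L^2}^2|\le\frac12|x|^2\|\nabla f\|_{L^2}^2$,
it follows from \eqref{eq:c} that $\Var\tilde Y\to\Sigma^2$.

It remains to prove asymptotic normality. Divide the plane into squares $Q$ of side
$\delta^{1/3}$ and put $\chi_{i,Q}:=\int_Q\eta_if_i$. If the grid is shifted uniformly
at random, it separates two points $x,x'$ with probability at most
$2|x-x'|\delta^{-1/3}$. By \eqref{eq:c}, $\int|x|c(x)\dd x\le C\delta^{3/2}$. So for
some position of the grid
\[
 \Theta:=\sum_i\sum_{Q\ne Q'}\int_Q\int_{Q'}c(x-x')\,|f_i(x)|\,|f_i(x')|\,\dd x\,\dd x'
 \le C\delta^{3/2-1/3}\sum_i\|f_i\|_{L^2}^2\le C\delta^{1/6}.
\]
In particular $\sum_{i,Q}\Var\chi_{i,Q}\to\Sigma^2$. We apply \eqref{eq:newman} to the
associated variables $\int_Q\eta_if_i^\pm$, splitting off one factor at a time and
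treating real and imaginary parts separately. For $\lambda\in\R$ this gives
\[
 \Big|\bbE\big[e^{\mathrm i\lambda\tilde Y}\big]
 -\prod_{i,Q}\bbE\big[e^{\mathrm i\lambda\chi_{i,Q}}\big]\Big|\le C\lambda^2\Theta\to0 .
\]
Finally, by the Minkowski and H\"older inequalities,
\[
 \sum_{i,Q}\bbE[\chi_{i,Q}^4]\le C\sum_{i,Q}\Big(\int_Q|f_i|\Big)^4
 \le C\delta^2\sum_i\int f_i^4\le C\delta .
\]
By Lyapunov's theorem the product tends to $e^{-\lambda^2\Sigma^2/2}$.\qed

\appendix

\section{The fourth moment of a short block}\label{sec:app}

We prove Lemma~\ref{lem:fourth} by the resolvent method for point interactions of
\cite{DFT94,GQT21}. We may take $x=\theta=0$. Write $V=V^0_{\sigma,r}(0)$ and
$\kappa=\kappa(r)$.

For a pair $\alpha=\{a,a'\}\subset\{1,2,3,4\}$ let $w_\alpha:=x_a-x_{a'}$ and
$R_\alpha:=R(w_\alpha)$, as functions on $(\R^2)^4$. Expand $\bbE[(V-1)^4]$ in powers
of $\beta^2$. By inclusion and exclusion, the terms that remain are indexed by
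time-ordered sequences of pairs $\alpha_1,\dots,\alpha_n$ whose union is $\{1,2,3,4\}$.
They are all nonnegative, and each contains at least two different pairs. If $r\le2$,
their sum is at most $\sum_{n\ge2}(12\beta^2\|R\|_\infty)^n/n!\le C\kappa^2$. From now
on $2<r\le2\sigma$.

\emph{Step 1: reduction to an operator bound.} We have
$V=\int g_{r+\sigma}(z)V_z\,\dd z$, where
$V_z:=\E[e_{\sigma,r}(B)\mid B_0=0,\,B_{r+\sigma}=z]$. By shear invariance the law of
$V_z$ does not depend on $z$, so $\|V-1\|_4\le\|V_0-1\|_4$. Let $Q_s$ be the heat
semigroup on $(\R^2)^4$ and let $F:=g_\sigma^{\otimes4}$. Then
$\bbE[(V_0-1)^4]\le Cr^4N(r-\sigma)$, where
\[
 N(T):=\sum_{\alpha_1,\dots,\alpha_n}\beta^{2n}\int_{s_0+\dots+s_n=T}
 \big\langle F,Q_{s_0}R_{\alpha_1}Q_{s_1}\cdots R_{\alpha_n}Q_{s_n}F\big\rangle\,
 \dd s_1\cdots\dd s_n
\]
and the sum is over the sequences described above.

For $0\le s'\le r$ we have $Q_sF\le CQ_{s+s'}F$. Enlarging $s_0$, we get
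$N(T)\le CN(T+s')$. Consequently
\begin{equation}\label{eq:laplace}
 N(r-\sigma)\le\frac Cr\int_0^\infty e^{-T/r}N(T)\,\dd T
 =\frac Cr\sum_{\alpha_1,\dots,\alpha_n}\big\langle\psi_{\alpha_1},
 A_{\alpha_1\alpha_2}\cdots A_{\alpha_{n-1}\alpha_n}\psi_{\alpha_n}\big\rangle,
\end{equation}
where
\[
 Q:=\int_0^\infty e^{-s/r}Q_s\,\dd s,\qquad \psi_\alpha:=\beta\sqrt{R_\alpha}\,QF,\qquad
 A_{\alpha\alpha'}:=\beta^2\sqrt{R_\alpha}\,Q\sqrt{R_{\alpha'}} .
\]
Since $\|\sqrt{R_\alpha}\,Q_sF\|_{L^2}^2\le C\sigma^{-5}$, we have
$\|\psi_\alpha\|_{L^2}^2\le C\beta^2r^{-3}$.

\emph{Step 2: the operators.} The semigroup $Q_s$ acts as $e^{s\Delta}$ in the variable
$w_\alpha$, and as a heat semigroup in the orthogonal variables. Taking the Fourier
transform in the latter and using \eqref{eq:Psi}, we find
$\|A_{\alpha\alpha}\|\le1-\beta^2/(2\kappa)$.

For $\alpha\ne\alpha'$ we claim that $\|A_{\alpha\alpha'}\|\le C\beta^2$. Use the
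coordinates $(y,z)=(w_\alpha,w_{\alpha'})\in\R^4$, together with the four coordinates
orthogonal to them. In the latter, $Q_s$ is a contraction. In $(y,z)$ it is a
convolution with a nondegenerate Gaussian kernel, whose integral over $s$ is at most
$C/(|y|^2+|z|^2)$. So it is enough to bound, for $f,f'\ge0$ in $L^2(\R^4)$, the integral
\[
 \int\frac{\sqrt{R(y)}\,f(y,z)\,\sqrt{R(z')}\,f'(y',z')}{|y-y'|^2+|z-z'|^2}
 \,\dd y\,\dd z\,\dd y'\,\dd z' .
\]
The kernel $(|a|^2+|a'|^2)^{-1}$ has norm at most $\pi^2$ on $L^2(\R^2)$, by Schur's
test with the function $|a|^{-1}$. We use this for fixed $y$ and $z'$, with $a=y'-y$ and
$a'=z-z'$. We then apply the Cauchy--Schwarz inequality in $y$ and in $z'$. Since
$\int R=1$, the integral is at most $\pi^2\|f\|_{L^2}\|f'\|_{L^2}$, which proves the
claim.

\emph{Step 3: summation.} Group each sequence in \eqref{eq:laplace} into its $k\ge2$
maximal runs of equal pairs. Summing over the length of a run gives a factor at most
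$\sum_{l\ge0}\|A_{\alpha\alpha}\|^l\le2\kappa/\beta^2$. Each change of pair gives a
factor at most $C\beta^2$. Therefore, for small $\kappa$,
\[
 \bbE[(V-1)^4]\le Cr^4\cdot\frac1r\cdot\frac{\beta^2}{r^3}
 \sum_{k\ge2}6^k\Big(\frac{2\kappa}{\beta^2}\Big)^k(C\beta^2)^{k-1}\le C\kappa^2 .
\]
This proves Lemma~\ref{lem:fourth}.\qed

\end{document}
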